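\documentclass[12pt]{article}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\Cc}{\mathcal C}
\newcommand{\F}{\mathcal F}
\newcommand{\X}{\widehat X}

\title{Dilations by $p^aq^b$: Three-Point Configurations\\ and Invariant Subsets of the Two-Torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For coprime integers $p,q\geq2$, we study dilations of subsets of the circle by the numbers $p^aq^b$. We show that every sufficiently large set has a dilate which contains any three prescribed points, up to a rotation and a prescribed error. No dimension or Diophantine condition is imposed on the set, and coprimality is necessary. This settles the three-point case of the question whether $\{2^a3^b\}$ is a Glasner set; the full question remains open. We also characterise the proper closed subsets $X$ of the two-torus with $pX=qX=X$. Each consists of finitely many rational circles, finitely many rational points and finitely many explicit infinite families of rational points.
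\end{abstract}

\section{Introduction}

Let $\T=\R/\Z$. A set $S$ of integers is called a \emph{Glasner set} if, for every infinite $A\subset\T$ and every $\varepsilon>0$, some dilate $sA$ with $s\in S$ is $\varepsilon$-dense. Glasner \cite{G} proved that the positive integers have this property. Berend and Peres \cite{BP} and Alon and Peres \cite{AP} obtained it for sparser sets, such as the values of a polynomial and the primes, together with versions for large finite sets $A$.

Here we take $S=\{p^aq^b\mid a,b\geq0\}$. For multiplicatively independent $p$ and $q$, Furstenberg \cite{F} showed that $\T$ is the only infinite closed $S$-invariant subset of $\T$. His theorem concerns the union of all the dilates of a set, and much less is known about a single dilate. By \cite{BP}, the semigroup generated by $2$ and $6$ is not a Glasner set. The corresponding question for $2$ and $3$ is recorded as open by Schmieding \cite{S}, who obtains dense dilates for Ahlfors regular sets of positive dimension. For related recent work, see Kra and Schmieding \cite{KS} and Hochman \cite{H}.

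The Glasner property says that every finite configuration occurs, approximately and up to rotation, in some dilate of $A$. For two points this is easy, because the ratios of consecutive elements of $S$ tend to $1$. To our knowledge, the case of three points was not known. We prove it for all coprime $p,q$, uniformly over large finite sets (see Theorem \ref{three}). It fails whenever $p$ and $q$ have a common factor (see Example \ref{common}). We do not obtain four or more points.

The natural setting for three points is the diagonal action of $S$ on $\T^2$. This action is reducible, so Berend's extension \cite{B} of Furstenberg's theorem does not apply. Meiri and Peres \cite{MP} proved that closed invariant subsets of $\T^k$ have integer Hausdorff dimension, and Maucourant \cite{Ma} found a non-homogeneous orbit closure in $\T^4$. For Cartan actions on tori, Lindenstrauss and Wang \cite{LW} showed that transitive topological self-joinings are homogeneous in rank at least three, and they gave a counterexample in rank two. We show that sets of their type are the only non-homogeneous parts which a closed set $X\subset\T^2$ with $pX=qX=X$ can have (see Theorem \ref{structure} and Example \ref{special}). In particular, $X=\T^2$ as soon as $X$ contains one point $(\alpha,\beta)$ with $1,\alpha,\beta$ linearly independent over $\Q$.

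We now describe the method. The exponents $(a,b)$ for which $p^aq^bx$ is close to $0$ form disjoint triangles in the plane. This picture appears, for instance, in Kadyrov \cite{K}, and is related to the geometry used in \cite{LW,Ma}. For a non-dense orbit in $\T^2$, we draw these triangles for finitely many linear forms. Measure rigidity \cite{R,EL} shows that triangles of the other forms fill most of a strip beside any long side. We then count in two directions. If sides are covered by few triangles, few patterns occur along sides. If few patterns occur, few triangles can cross a side. Two rounds of this argument, followed by bounds for linear forms in logarithms, show that a long side is essentially covered by just two triangles (see Proposition \ref{two}). Both theorems follow from this.

Except in Example \ref{common}, the integers $p,q\geq2$ are coprime. In Sections 2 and 3, $X$ is a fixed proper closed subset of $\T^2$ with $SX\subset X$. The letters $C,c$ denote positive constants which depend only on $p,q,X$ and may change from line to line. Numbered constants remain fixed, and $C_R$ may also depend on $R$.

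\section{The action on the solenoid and its triangles}

In this section we pass to an invertible action, state the results which we quote, and derive the consequence of measure rigidity on which the later arguments rest.

Put $\Gamma=\{p^aq^b\mid a,b\in\Z\}$ and $D=\Z[1/pq]$. Let $K_0=\R$ with its usual absolute value $|\cdot|_0$, and let
\[
K_1=\prod_{\ell\mid p}\Q_\ell,\qquad O_1=\prod_{\ell\mid p}\Z_\ell,\qquad
|u|_1=\inf\{p^{-a}\mid u\in p^aO_1\}.
\]
Define $K_2,O_2,|\cdot|_2$ in the same way with $q$. The index $v\in\{0,1,2\}$ is read modulo $3$. For $s\in\Gamma$ we have $|su|_v=|s|_v|u|_v$ and $|s|_0|s|_1|s|_2=1$. Multiplication by a fixed nonzero integer changes $|u|_v$ by a bounded factor. The closure of $\Gamma$ in $K_v^\times$ is an open subgroup. Any nonzero $r\in D$ has a multiple $sr\in\Z$ with $s\in\Gamma$ and $|sr|_1=|sr|_2=1$. Therefore
\begin{equation}\label{product}
|r|_0|r|_1|r|_2\geq1\qquad(0\neq r\in D).
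\end{equation}

The ring $D$ is a cocompact lattice in $\A=K_0\times K_1\times K_2$, and the solenoid $\Sigma=\A/D$ has dual group $D$. Preimages in $\A$ or $\A^2$ are called \emph{lifts}. Let $\pi:\Sigma\to\T$ be the quotient by $O_1\times O_2$; we also apply it coordinatewise. The maps $x\mapsto\pi((pq)^{-j}x)$ exhibit $\Sigma$ as an inverse limit of circles. Set
\[
\X=\{x\in\Sigma^2\mid \pi(sx)\in X\text{ for all }s\in\Gamma\}.
\]
If $pX=qX=X$, then $\pi(\X)=X$ by compactness.

We use the following known results. The first is Furstenberg's theorem, transferred to the inverse limit, and the second is a special case of Theorem 1.1 of \cite{EL}.

\begin{thm}\label{known}
\begin{enumerate}
\item[$(1)$] {\rm\cite{F}} A proper closed subset of $\Sigma$ invariant under a finite index subgroup of $\Gamma$ is a finite set of torsion points.
\item[$(2)$] {\rm\cite{EL}} An ergodic $\Gamma$-invariant probability measure on $\Sigma^2$ is an average of finitely many measures $\mu_j$ which are invariant and ergodic for a finite index subgroup $\Gamma'$. Each $\mu_j$ is invariant under translation by a closed $\Gamma'$-invariant subgroup $G_j$, and every element of $\Gamma'$ has entropy zero for the image of $\mu_j$ on $\Sigma^2/G_j$.
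\item[$(3)$] {\rm\cite{BW,Y}} Let $\ell$ be $\infty$ or a prime dividing $pq$. If $\xi\in\Q^\times$ has logarithmic height ${\rm ht}(\xi)$ and $p^aq^b\xi\neq1$, then
\[
\log|p^aq^b\xi-1|_\ell\geq-C(1+{\rm ht}(\xi))\log(2+|a|+|b|).
\]
\item[$(4)$] {\rm\cite{M}} For $\xi,\xi'\in\Q^\times$, the equation $\xi s+\xi's'=1$ has only finitely many solutions $s,s'\in\Gamma$.
\end{enumerate}
\end{thm}

We regard elements of $\Z^2$ as linear forms on $\T^2$, $\Sigma^2$ and $\A^2$.

\begin{lem}\label{colours}
There is a finite set $\Cc\subset\Z^2$ of pairwise non-proportional forms, containing $(N,0)$ and $(0,N)$ for some $N\geq1$, with the following property. If $\chi_0\in\Z^2$ is primitive and a coset of $\ker\chi_0\subset\Sigma^2$ lies in $\X$, then this coset lies in $\ker\chi$ for some $\chi\in\Cc$.
\end{lem}

\begin{proof}
Every level curve of $\chi_0$ in $\T^2$ is $\|\chi_0\|^{-1}$-dense. As $X\neq\T^2$, only finitely many $\chi_0$ occur. For each of them, $\{y\mid\chi_0^{-1}(y)\subset\X\}$ is a finite set of torsion points by Theorem \ref{known}\,(1). Let $N$ annihilate all these points. Take the forms $N\chi_0$, up to sign, together with $(N,0)$ and $(0,N)$.
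\end{proof}

The elements of $\Cc$ are called \emph{colours}. Give the plane $\Pi=\{z\in\R^3\mid z_0+z_1+z_2=0\}$ the supremum norm. The map $s\mapsto\bar s=(\log|s|_v)_v$ embeds $\Gamma$ as a lattice in $\Pi$, and $S$ corresponds to the quadrant $z_1,z_2\leq0$. Using a bounded fundamental domain, choose $s(z)\in\Gamma$ with $\|z-\overline{s(z)}\|\leq\kappa$ and $s(z+\bar\gamma)=\gamma s(z)$. By Theorem \ref{known}\,(3), we can fix $B\geq\log_2(pq)$ such that
\begin{equation}\label{separation}
|(\gamma-1)u|_v\geq(2+\|\bar\gamma\|)^{-B}|u|_v
\qquad(1\neq\gamma\in\Gamma,\ u\in K_v).
\end{equation}

For $y\in\A$ and $z\in\Pi$, define
\[
\|y\|_z=\max_v e^{z_v}|y_v|_v,\qquad
\Delta(y)=\{z\in\Pi\mid\|y\|_z\leq e^{-1}\}.
\]
On $\A^2$ we take the maximum over the two coordinates. By \eqref{product}, $\|r\|_z\geq1$ for $0\neq r\in D$. The number of $r\in D$ with $\|r\|_z\leq C$ is bounded independently of $z$.

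If $x\in\Sigma^2$ and $y$ is a lift of $\chi(x)$, we call $\Delta(y)$ a \emph{triangle of $x$ of colour $\chi$}. It is a wedge, a half-plane or all of $\Pi$ when one, two or three components of $y$ vanish. Triangles of the same colour which come from different lifts are at distance at least $\log(e-1)>1/2$.

Fix $N_1\geq1$ with $N_1\Z^2\subset\Z\psi+\Z\psi'$ for all distinct colours $\psi,\psi'$. Suppose that $I\subset\Delta(\eta)\cap\Delta(\eta')$, where the two triangles have distinct colours $\psi,\psi'$. Inverting the matrix with rows $\psi,\psi'$ gives a lift $w$ of $N_1x$ with
\begin{equation}\label{associated}
\psi(w)=N_1\eta,\qquad\psi'(w)=N_1\eta',\qquad\|w\|_z\leq C\quad(z\in I).
\end{equation}
We call $w$ the lift \emph{associated} with $I$. Below, ``bounded at $z$'' always means $\|\cdot\|_z\leq C$.

A \emph{side} of $x$, of colour $\chi$ and type $v$, is a compact segment $\sigma$ in a triangle $\Delta(y)$ of colour $\chi$ on which $e^{z_v}|y_v|_v=e^{-1}$. It need not be a whole edge. Write $|\sigma|$ for its length. Starting at the appropriate endpoint $z^*$, we use the coordinates
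\[
z(t,h)=z^*+t(\mathbf e_{v+1}-\mathbf e_{v+2})
+h(\mathbf e_v-\tfrac12\mathbf e_{v+1}-\tfrac12\mathbf e_{v+2}).
\]
Put $\sigma_h=\{z(t,h)\mid0\leq t\leq|\sigma|\}$, so that $\sigma_0=\sigma$. On $\sigma_h$ we have
\begin{equation}\label{sizes}
e^{z_v}|y_v|_v=e^{h-1},\qquad
e^{z_{v\pm1}}|y_{v\pm1}|_{v\pm1}\leq e^{-\min(t,|\sigma|-t)-h/2}.
\end{equation}
In these coordinates every triangle has the form
\begin{equation}\label{shape}
\{z(t,h)\mid\alpha-h/2\leq t\leq\beta+h/2,\ h\leq d\},
\end{equation}
where the parameters may be infinite. We call $d$ its \emph{top}. A triangle of $x$ whose colour differs from that of $\sigma$ is called \emph{foreign}.

\begin{lem}\label{liouville}
There is $C_1\geq1$ such that, for every side $\sigma$ and $h\geq C_1$, an interval of $\sigma_h$ lying in two triangles of different colours has length at most $h+C_1$. In particular, two distinct triangles with tops at least $C_1$ overlap on $\sigma$ in length at most $2C_1$.
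\end{lem}

\begin{proof}
Let $w$ be associated with the interval, let $l$ be its length, and put $r=\chi(w)-N_1y\in D$. For large $h$, \eqref{associated} and \eqref{sizes} give $r\neq0$. The maxima of $z_0,z_1,z_2$ on the interval have sum $l$. Hence $1\leq|r|_0|r|_1|r|_2\leq Ce^{h-l}$. For the second assertion, raise the overlap to height $C_1$.
\end{proof}

A side $\sigma$ of $x$ has \emph{margin} $\rho$ if $\pi(sx)\in X$ whenever $\bar s$ is within distance $\rho$ of $\sigma$. We use the same term for $\sigma_h$. If $x\in\X$, all margins are available.

\begin{prop}\label{strip}
Given $\varepsilon>0$ and $E\geq1$, there are $R,L$ with the following property. For every side $\sigma$ of length at least $L$ and margin $L$, there is $h\in[0,R]$ such that, for all $t\in[0,|\sigma|]$ outside a set of measure $\varepsilon|\sigma|$, the ball of radius $E$ about $z(t,h)$ lies in a foreign triangle.
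\end{prop}

\begin{proof}
Otherwise, for each positive integer $R$ there is a sequence of sides, with lengths and margins tending to infinity, for which no $h\in[0,R]$ works. Passing to subsequences, we may assume that all of them have the same colour $\chi$ and type $v$. Choose $z=z(t,h)$ uniformly from $[0,|\sigma|]\times[0,R]$. For fixed $R$, let $\nu_R$ and $\lambda_R$ be limits, along a common subsequence, of the laws of $s(z)x\in\Sigma^2$ and $s(z)y_v\in K_v$.

The measure $\nu_R$ is carried by $\X$, and $\chi_*\nu_R$ is the image of $\lambda_R$ in $\Sigma$ by \eqref{sizes}. Translating the rectangle shows that $\gamma\in\Gamma$ moves $\nu_R$ and $\lambda_R$ by at most $2\bigl|\log|\gamma|_v\bigr|/R$ in total variation. Let $W$ be the open set of $x$ such that, for some colour $\psi\neq\chi$, the point $\psi(x)$ has a lift $\eta$ with $\|\eta\|_0<e^{-1-E-\kappa}$. Then $\nu_R(W)\leq1-\varepsilon$. A limit $\nu$ of the $\nu_R$ is therefore $\Gamma$-invariant, is carried by $\X$, and satisfies $\nu(W)\leq1-\varepsilon$.

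We claim that $\chi_*\nu$ is Haar measure. The variation bound for $\lambda_R$ extends to the closure of $\Gamma$ in $K_v^\times$, which contains a small ball $V$ about $1$. Give $V$ normalised additive Haar measure. For a nontrivial character $\omega$ of $\Sigma$,
\[
\int\omega(u)\,d\lambda_R(u)=\iint_V\omega(gu)\,dg\,d\lambda_R(u)+O(1/R).
\]
The character $\omega$ is nontrivial on each field factor of $K_v$, so the inner integral tends to $0$ as $|u|_v\to\infty$. The $\lambda_R$-mass of a fixed bounded set also tends to $0$. This proves the claim.

Haar measure on $\Sigma$ is ergodic for every finite index subgroup of $\Gamma$. Thus, for almost every ergodic component of $\nu$, each $\mu_j$ in Theorem \ref{known}\,(2) projects to Haar measure and has positive entropy. It follows that $G_j$ is infinite. Its annihilator is then a $D$-submodule of $D^2$ of rank at most one, so $G_j$ contains $\ker\chi_0$ for a primitive $\chi_0$. By Lemma \ref{colours}, $\nu$ is carried by $\bigcup_{\psi\in\Cc}\ker\psi$. Since $\nu(\ker\chi)=0$, we get $\nu(W)=1$, a contradiction.
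\end{proof}

\section{Covering of sides by foreign triangles}

In this section we improve Proposition \ref{strip} until only two foreign triangles are needed along a side. We begin with the two counting lemmas.

We say that $\sigma_h$ \emph{splits into $j$ pieces} if it is a union of $j$ non-overlapping intervals, each of which has length at most $1$ or lies in a foreign triangle.

Let $\F$ be a family of pairs $(x,\sigma)$, with $\sigma$ a side of $x$, which is invariant under $(x,\sigma)\mapsto(sx,\sigma-\bar s)$. For a segment $\tau\subset\Pi$, let $Y(\tau)\subset\Sigma$ consist of all $\psi(x)$, $\psi\in\Cc$, such that $x$ has a side in $\F$ which is a translate of $\tau$ by a vector of norm at most $\kappa+1$. Put
\[
Q(\tau)=\{w\in\A\mid\|w\|_z\leq1\text{ for all }z\in\tau\}.
\]
Let $P_\F(n)$ be the least positive integer such that, whenever $|\tau|\leq n$, the set $Y(\tau)$ is covered by that many translates of the image of $Q(\tau)$. Thus $P_\F$ counts the patterns which occur along sides in $\F$.

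\begin{lem}\label{patterns}
Let $j\geq1$. Suppose that for every side $\sigma$ in $\F$ of length at most $n$, there is $h\in[0,R]$ such that $\sigma_h$ splits into at most $j$ pieces. Then
\[
P_\F(n)\leq C_R(2+n/j)^{Cj}.
\]
\end{lem}

\begin{proof}
Fix $\tau$, and consider a pair $(x,\sigma)$ contributing to $Y(\tau)$. Let $\chi$ and $y$ be the colour and the lift of $\sigma$. Round each division point down and up to $\Z\cup\{|\tau|\}$. This gives at most $2j+2$ marks $t_i$, including $0$ and $|\tau|$. Each interval $[t_i,t_{i+1}]$ of $\sigma_h$ of length greater than $1$ lies in a triangle $\Delta(\eta_i)$ of a colour $\psi_i\neq\chi$. Choose $s_i\in\Gamma$, depending only on $\tau,\lfloor h\rfloor,t_i$, with $\bar s_i$ within distance $C$ of $z(t_i,h)$.

Record $\lfloor h\rfloor$, the marks and the colours. Record also the points $s_ix$, $s_iy$, $s_i\eta_i$ and $s_{i+1}\eta_i$ to a small fixed accuracy $\delta$. These points lie in fixed compact sets, so there are at most $C_R(2+n/j)^{Cj}$ records.

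Suppose that $x$ and $x'$ have the same record. Then $x-x'$ has lifts $w_i$ with $\|w_i\|_{\bar s_i}\leq\delta$. Two lifts of one point which are both small at the same place are equal. For small $\delta$, this gives $w_i=w_{i+1}$ when $t_{i+1}-t_i\leq1$. For the other intervals it gives
\[
\chi(w_i)=y-y'=\chi(w_{i+1}),\qquad
\psi_i(w_i)=\eta_i-\eta_i'=\psi_i(w_{i+1}),
\]
and again $w_i=w_{i+1}$. Hence a single lift of $x-x'$ has norm at most $C_R$ at both ends of $\tau$, and so on all of $\tau$. Each record therefore accounts for at most $C_R$ translates of $Q(\tau)$.
\end{proof}

\begin{lem}\label{rare}
Let $\sigma$ be any side of $x$, of type $v$, and let $h\in[0,R]$ and $m\geq1$. Let $\tau$ be a segment of length $m$ with $\max_\tau z_v=m$ and $\max_\tau z_{v\pm1}=0$. Let $Z$ be the set of $t\in[0,|\sigma|]$ such that some translate of $z(t,h)+\tau$ by a vector of norm at most $1$ is a side of $x$ in $\F$. Then the number of unit intervals needed to cover $Z$ is at most
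\begin{enumerate}
\item[$(a)$] $C_RP_\F(m)(1+|\sigma|e^{-m/B})$ in all cases;
\item[$(b)$] $CP_\F(m)|\sigma|e^{-m/B}$ if $|\sigma|$ is sufficiently large in terms of $R$ and $m$.
\end{enumerate}
\end{lem}

\begin{proof}
It suffices to count the set $Z'=\{s(z(t,h))\mid t\in Z\}$. For $s\in Z'$, the image of $sy$ lies in $Y(\tau)$, and the components $sy_{v\pm1}$ are bounded. Also
\[
Q(\tau)=\{w\mid |w_v|_v\leq e^{-m},\ |w_{v\pm1}|_{v\pm1}\leq1\}.
\]
As $D$ is discrete, the set $H=\{sy_v\mid s\in Z'\}$ meets each unit ball of $K_v$ in a set covered by $CP_\F(m)$ balls of radius $e^{-m}$.

We have $c\leq|sy_v|_v\leq C_R$. By \eqref{separation}, distinct elements of $Z'$ belonging to one small ball are at distance at least $ce^{m/B}-2$ in $\Pi$. This proves $(a)$.

For $(b)$, let $u=s(z(0,h))y_v$. Since the closure of $\Gamma$ is open, there is a set $\Phi\subset\Gamma$ of at least $ce^{m/B}$ elements such that the points $\gamma u$, $\gamma\in\Phi$, are $e^{-m}$-separated and lie within $\min(1,|u|_v/2)$ of $u$. When $v\neq0$, we use here a largest component of $u$ and the inequality $B\geq\log_2(pq)$. By compactness, $\max_\Phi\|\bar\gamma\|$ can be bounded in terms of $R,m$.

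Consider the $s\in\Gamma$ whose height differs from $h$ by at most $\kappa+1$. For each of them, the points $\gamma sy_v$ are $ce^{-m}$-separated and lie in a ball of radius $C$. So at most $CP_\F(m)$ of them belong to $H$. Counting the pairs $(s,\gamma)$ with $\gamma s\in Z'$ gives
\[
|Z'|\,|\Phi|\leq CP_\F(m)\bigl(1+|\sigma|+\max_\Phi\|\bar\gamma\|\bigr),
\]
and $(b)$ follows.
\end{proof}

We apply this lemma to two shapes, written as displacements in the coordinates $(t,h)$. The \emph{horizontal} shape is $\{(t,m)\mid|t|\leq m/2\}$, and the \emph{slanted} shape is $\{(-h/2,h)\mid0\leq h\leq m\}$.

Apply Proposition \ref{strip} with an integer $E$, and cut $\sigma_h$ into intervals of length $E$ and a remainder. Each full interval lies in a foreign triangle or in the exceptional set. Thus, for a side of margin $L$ and length at most $n$, some $\sigma_h$ splits into at most $(\varepsilon+1/E)n+E+L+1$ pieces. Choose $\varepsilon$ small and $E$ large, and put $\rho_0=L$. By Lemma \ref{patterns}, the counting function $P_0$ of the sides of margin $\rho_0$ satisfies
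\begin{equation}\label{start}
P_0(n)\leq Ce^{n/(20B)}.
\end{equation}
Call a side of length $n$ \emph{admissible} if it has margin $\rho_0+2B\log(2+n)$. Let $P\leq P_0$ be the counting function of the admissible sides, and put
\[
\Lambda(n)=\exp\bigl((\log n)^{1/4}\bigr).
\]

\begin{prop}\label{few}
Every admissible side of sufficiently large length $n$ splits into at most $\Lambda(n)$ pieces, in such a way that the foreign triangles used have tops at least $C_1$.
\end{prop}

\begin{proof}
\textbf{Step 1:} We first choose constants. By \eqref{start}, there is an integer $E$ with $C\sum_{m\geq E}P(m)e^{-m/B}\leq1/8$, where $C$ is the constant of Lemma \ref{rare}\,$(b)$. Take $R,L$ from Proposition \ref{strip} for this $E$ and $\varepsilon=1/2$. Then choose $E'\geq E$ with $C_R\sum_{m>E'}P(m)e^{-m/B}\leq1/8$, where $C_R$ is the constant of Lemma \ref{rare}\,$(a)$. These choices depend only on $p,q,X$.

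Let $\sigma$ be admissible of length $n$, and put $M=\lceil B\log n\rceil$. The auxiliary sides used below have length at most $R+M$ and lie within distance $2R+M+2$ of $\sigma$. For large $n$ they are admissible, and $\sigma$ has margin $L$. Call a foreign triangle \emph{tall} if it meets $\sigma_R$ and has top at least $R+M$.

\textbf{Step 2:} There are at most $CP(M)$ tall triangles. Indeed, at most $|\Cc|$ of them contain $z(0,R)$. By \eqref{shape}, each of the others has a side of the slanted shape, of length $M$, starting on $\sigma_R$. A unit interval contains boundedly many of these starting points, because triangles of one colour are $1/2$-separated. Now apply Lemma \ref{rare}\,$(a)$, noting that $ne^{-M/B}\leq1$.

\textbf{Step 3:} Let $\sigma'\subset\sigma$ have length $l$, and suppose that $\sigma'_R$ meets no tall triangle. We show that
\begin{equation}\label{gap}
l\leq CMP(R+M).
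\end{equation}
We may assume that $l\geq L$ and that Lemma \ref{rare}\,$(b)$ applies to $\sigma'$ for all integers $m\leq E'$. By Proposition \ref{strip}, there is $h\in[0,R]$ such that at least half of the points $z(t,h)$ of $\sigma'_h$ lie in a foreign triangle with top $d\geq h+E$. Such a triangle has $d<R+M$, since otherwise it would be tall and would contain $z(t,R)$. Hence $m=\lfloor d-h\rfloor$ lies in $[E,R+M]$. The top edge contains the segment $\{z(t',d)\mid|t'-t|\leq m/2\}$.

Apply Lemma \ref{rare} to the horizontal shape, using $(b)$ for $m\leq E'$ and $(a)$ for $m>E'$. Summing over $m$ gives
\[
l/2\leq l/8+l/8+C(R+M)P(R+M),
\]
which proves \eqref{gap}.

\textbf{Step 4:} The tall triangles cover $\sigma_R$ apart from at most $CP(M)$ gaps satisfying \eqref{gap}. On descending to $\sigma$, each triangle loses length at most $R$. Thus $\sigma$ splits into at most
\begin{equation}\label{feedback}
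CMP(R+M)^2
\end{equation}
pieces, and only tall triangles are used. By \eqref{start}, this number is at most $Cn^{1/10}\log n$. Lemma \ref{patterns} now gives $P(n)\leq C\exp(n^{1/5})$. Inserting this improved bound in \eqref{feedback} proves the proposition.
\end{proof}

A point $t\in[0,|\sigma|]$ is called a \emph{$(g,d)$-junction} if two distinct foreign triangles with tops at least $d$ meet $\sigma$ within distance $g$ of $z(t,0)$.

\begin{lem}\label{junction}
There is $C_2$ such that, if $d\geq C_2(g+1)\log(2+|\sigma|)$, any two $(g,d)$-junctions on $\sigma$ are at distance at most $2g+C_2$. This also holds for junctions belonging to two different points of $\Sigma^2$ which share the side $\sigma$ and its lift $y$.
\end{lem}

\begin{proof}
We may assume that $d\geq2g$. At a junction $t$, both triangles contain $\{z(t,h)\mid2g\leq h\leq d\}$, so their colours differ. Let $w$ be the lift associated with this segment. Put $s=s(z(t,0))$ and $\xi=s(N_1y-\chi(w))\in D$. Then
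\[
|\xi-N_1sy_v|_v\leq Ce^{-d},\qquad |\xi|_{v\pm1}\leq Ce^g.
\]
For large $C_2$, it follows that $c\leq|\xi|_v\leq C$ and ${\rm ht}(\xi)\leq C(g+1)$.

Let $t'>t+2g+C_2$ be another junction, with data $s',\xi'$, and put $\gamma=s'/s$. Then $|\gamma\xi-\xi'|_v\leq Ce^{-d}$. If $\gamma\xi=\xi'$, then $|\xi'|_{v+2}\leq Ce^{g-(t'-t)}$, contrary to \eqref{product}. Otherwise, let $\ell$ be a place occurring in $K_v$. We have $\log|\gamma\xi/\xi'-1|_\ell\leq-cd+C(g+1)$. Theorem \ref{known}\,(3) gives $d\leq C(g+1)\log(2+|\sigma|)$, which is false for large $C_2$.
\end{proof}

Call $\sigma$ \emph{free} if every $\sigma_h$, $h\geq0$, has margin $\rho_0+2B\log(2+|\sigma|)$.

\begin{prop}\label{two}
There is $C_3$ such that the following holds for any family of at most three free sides of the same sufficiently large length $n$. For some $r\in[n^{1/2},n^{3/4}]$, each side contains one or two non-overlapping intervals such that:
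\begin{enumerate}
\item[$(1)$] each has length at least $r$ and lies in a foreign triangle with top at least $n^{1/3}$;
\item[$(2)$] the uncovered part at either end has length at most $r/\Lambda(n)^3$;
\item[$(3)$] if there are two intervals, their triangles are distinct and the gap between them has length at most $C_3$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $\Lambda=\Lambda(n)$. Split each side as in Proposition \ref{few}, with as few pieces as possible. By convexity, different pieces of length greater than $1$ lie in different triangles.

Let $G(r)$ be the total number of pieces of length at least $r$. Each side has a piece of length at least $n^{3/4}$, and $G\leq3\Lambda$. There are at least $(\log n)^{3/4}/16$ numbers $r=n^{3/4}\Lambda^{-4i}$ in $[n^{1/2},n^{3/4}]$. For large $n$, one of them must satisfy
\[
G(r/\Lambda^4)\leq\tfrac{11}{10}G(r).
\]
Fix this $r$ and call the pieces of length at least $r$ \emph{long}. The intervals between consecutive long pieces, and those left at the ends, are called \emph{bridges}; they may be single points. All but at most $G(r)/10$ bridges contain only pieces shorter than $r/\Lambda^4$. These have length at most $r/\Lambda^3$, and we call them \emph{short}.

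Suppose that the triangle of a long piece has finite top $d$. Raising a subinterval of length $r$ to height $d$ gives an admissible side of that triangle. By Proposition \ref{few} and Lemma \ref{liouville}, we have $r\leq\Lambda(d+C_1)\leq2\Lambda d$. So the triangle of every long piece has top at least $r/(2\Lambda)\geq n^{1/3}$.

Each short inner bridge therefore gives an $(r/\Lambda^3,r/(2\Lambda))$-junction. By Lemma \ref{junction}, there is at most one such bridge on each side. Hence $G(r)-3\leq3+G(r)/10$, and $G(r)\leq6$. Thus all bridges are short, and each side has at most two long pieces. This proves the assertion with $r/\Lambda^3$ in place of $C_3$.

Now let $\Delta,\Delta'$ be the two triangles on a side, and extend their intervals towards each other as far as possible. Suppose that the remaining gap has large length $g$. Apply what we have proved to the concentric subsegment of length $3g$. We obtain at most two intervals which cover all but $g/10$ of it. Each outer third overlaps one of them in length greater than $2C_1$. By Lemma \ref{liouville}, the two intervals lie in $\Delta$ and $\Delta'$. They then miss the middle third, a contradiction. Hence $g$ is bounded.
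\end{proof}

\section{Dilations of large sets and characterisation of closed invariant sets}

In this section we prove the two main results and give examples which show the roles of their hypotheses.

\begin{thm}\label{three}
Let $p,q\geq2$ be coprime and let $U\subset\T^2$ be nonempty and open. There is $k=k(p,q,U)$ such that, for every $A\subset\T$ with at least $k$ elements, there are $s\in S$ and $a,a',a''\in A$ with
\[
(sa'-sa,\ sa''-sa)\in U.
\]
\end{thm}

\begin{proof}
Take $X=\{x\in\T^2\mid Sx\cap U=\emptyset\}$. Suppose that $A$ has $k$ elements, with $k$ large, and that $(a'-a,a''-a)\in X$ for all $a,a',a''\in A$. All constants below are independent of $A$. We use real representatives for its elements.

\textbf{Step 1:} We find a large subset of $A$ whose differences are very close to elements of $D$. Let $\delta\leq1/k$ be the least distance between points of $A$, and choose $a_*\in A$ with $a_*+\delta\in A$. For $a\in A$, let $x_a\in\Sigma^2$ have the lift $((\delta,0,0),(a-a_*,0,0))$. Then $\pi(x_a)\in X$.

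All the $x_a$ have the triangle $\{z_0\leq n_*\}$ of colour $(N,0)$, where $n_*=-1-\log(N\delta)$. The segment
\[
\sigma=\{z\mid z_0=n_*,\ z_1,z_2\leq-\sqrt{n_*}\}
\]
is a common free side, of length $n=n_*-2\sqrt{n_*}$. Apply Proposition \ref{two} to each $x_a$. Write the second coordinates of the lifts associated with the first and the last interval as
\[
(N_1(a-a_*),0,0)-r_a,\qquad (N_1(a-a_*),0,0)-r'_a,\qquad r_a,r'_a\in D.
\]
If there is one interval, then $r_a=r'_a$. Otherwise $r_a-r'_a$ is bounded at a $(C_3,n^{1/3})$-junction. By Lemma \ref{junction}, these junctions lie within a bounded distance of one another as $a$ varies. So $r_a-r'_a$ takes boundedly many values.

Choose $A'\subset A$ with $|A'|\geq ck$ on which both $r_a-r'_a$ and the class of $r_a$ in the finite group $D/N_1D$ are constant. For $a,b\in A'$, put
\[
r_{ab}=(r_a-r_b)/N_1=(r'_a-r'_b)/N_1\in D.
\]
The first and last intervals reach to within $n^{3/4}$ of the ends of $\sigma$. Hence \eqref{associated} gives
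\begin{equation}\label{approx}
|a-b-r_{ab}|\leq C_4\delta,\qquad |r_{ab}|_1,\ |r_{ab}|_2\leq\exp(2n^{3/4}).
\end{equation}
At the cost of another constant factor, we may assume that the points of $A'$ are more than $C_4\delta$ apart in $\T$. Then $r_{ab}\notin\Z$ for $a\neq b$.

\textbf{Step 2:} We select three differences with well separated denominators. The group $D/\Z$ embeds in $K_1/O_1\times K_2/O_2$. Interchanging $p$ and $q$ if necessary, we find at least $\sqrt{|A'|}$ elements of $A'$ with $|r_{ab}|_1>1$ for all distinct $a,b$ among them. Every ball in $K_1$ is a union of $p$ balls of the next smaller radius. Passing repeatedly to a most populated smaller ball, we find $b$ for which $|r_{ab}|_1$ takes at least $\frac12\log_p|A'|$ distinct values greater than $1$.

Let $C_5\geq\rho_0$ be a large constant. If $k$ is large enough, we can choose $a_1,a_2,a_3$ such that the elements and numbers
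\[
y^i=(a_i-b,0,0)-r_{a_ib}\in\A,\qquad m_i=1+\log|Ny^i_1|_1
\]
satisfy $m_1,\ m_2-m_1,\ m_3-m_2\geq C_5$. By \eqref{approx}, $m_3\leq2n^{3/4}+1$, and the edge of type $1$ of $\Delta(Ny^i)$ contains
\[
\sigma^i=\{z\mid z_1=-m_i,\ n/4\leq z_0\leq3n/4\}.
\]
Each pair $(y^i,y^j)$ represents a point of $\Sigma^2$ which projects into $X$. As a side of such a point, $\sigma^i$ has margin $m_i$.

\textbf{Step 3:} Suppose that $m_2\geq\rho_0+2B\log(2+n)$. For the point represented by $(y^2,y^3)$, the side $\sigma^2$ is admissible. By Proposition \ref{few}, it contains an interval of length at least $n/(2\Lambda(n))$ in a foreign triangle. Let $u$ be the second coordinate of the associated lift. The element $r=u-N_1y^3$ of $D$ satisfies
\[
|r|_0|r|_1|r|_2\leq C\exp\Bigl(m_3-m_2-\frac{n}{2\Lambda(n)}\Bigr)<1.
\]
So $r=0$, and $N_1y^3$ is bounded on the interval. This gives $m_3-m_2\leq C$, which is false for large $C_5$.

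\textbf{Step 4:} Suppose that $m_2<\rho_0+2B\log(2+n)$. Consider the point represented by $(y^1,y^2)$, and put $m=m_2-m_1$. The horizontal shape of length $m$, based at any point of the middle half of $\sigma^2$, lies in $\sigma^1$. It is thus a side of margin $\rho_0$. Lemma \ref{rare}\,$(a)$ and \eqref{start} give
\[
n/4\leq Ce^{m/(20B)}(1+ne^{-m/B})\leq Cn^{1/10}+Cne^{-C_5/(2B)}.
\]
This too is false when $C_5$, and then $k$, are large enough.
\end{proof}

Taking for $U$ a small neighbourhood of $(1/3,2/3)$, we get the following.

\begin{cor}
For every $\varepsilon>0$, every sufficiently large $A\subset\T$ has a dilate $sA$, $s\in S$, which meets each arc of length $1/3+\varepsilon$.
\end{cor}

The next example, which is of the kind found in \cite{BP}, shows that coprimality is necessary in Theorem \ref{three}.

\begin{example}\label{common}
Let a prime $\ell$ divide both $p$ and $q$, and let $A=\{\ell^{-i!}\mid i\geq i_0\}$. Write $s=p^aq^b$ and $m=a+b$, and let $i\geq i_0$ be least with $i!>m$. The points of index less than $i$ are sent to $0$. Those of index greater than $i$ are sent to within $(pq)^{i!}\ell^{-(i+1)!}$ of $0$. For large $i_0$, every dilate thus has at most one point at distance more than $1/100$ from $0$.
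\end{example}

A \emph{rational circle} in $\T^2$ is a translate of a one-dimensional subtorus by a rational point. Call $x\in\Sigma^2$ \emph{special} if there are pairwise non-proportional forms $\chi_0,\chi_1,\chi_2\in\Z^2$ such that $\chi_v(x)$ has a nonzero lift $\eta_v\in K_v$ for each $v$. There is then a relation $\sum b_v\chi_v=0$ with nonzero integers $b_v$, and
\begin{equation}\label{rational}
(b_0\eta_0,b_1\eta_1,b_2\eta_2)\in D.
\end{equation}
In particular $\eta_0\in\Q$. As $\pi(K_1)\subset\Q/\Z$, all points of $\pi(\Gamma x)$ are rational.

\begin{thm}\label{structure}
Let $p,q\geq2$ be coprime and let $X\neq\T^2$ be a closed subset with $pX=qX=X$. Then $X$ is the union of finitely many rational circles, finitely many rational points, and finitely many sets $\pi(\Gamma x)$ with $x$ special.
\end{thm}

\begin{proof}
Let $Z=\bigcup_{\chi\in\Cc}\ker\chi$. This is a finite union of torsion cosets of subgroups isomorphic to $\Sigma$. By Theorem \ref{known}\,(1), $\pi(\X\cap Z)$ is a finite union of rational circles and rational points. Since $X=\pi(\X)$, it remains to study $x\in\X\setminus Z$. All sides of $x$ are free, and none of its triangles is the whole plane.

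\textbf{Step 1:} Apply Proposition \ref{two} to two sides of a triangle which start at a common vertex $o$ and lie on different edges. Let $w,w'$ be the lifts associated with the intervals nearest to $o$. We claim that $w=w'$ and that this lift is bounded at $o$.

Let the sides have types $v,v'$, let $v''$ be the third index, and put $g=r/\Lambda(n)^3$. For $i=v,v',v''$ respectively, the numbers $e^{o_i}|w_i|_i$ are at most $C$, $Ce^g$, $Ce^{-r}$. For $w'$ the bounds are $Ce^g$, $C$, $Ce^{-r}$. Since $Ce^{2g-r}<1$, \eqref{product} gives $w=w'$. The two sets of bounds together prove the claim.

\textbf{Step 2:} We show that there is $n_1$ such that, if $x$ has a bounded triangle $\Delta=\Delta(y)$ with edges of length $n\geq n_1$, then $x$ has an unbounded triangle.

Apply Proposition \ref{two} to the three edges. Step 1 gives a lift of $N_1x$ at each vertex. Suppose that these three lifts are distinct. Then each edge has a junction, at which the difference of the two adjacent lifts is bounded. We get a relation
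\[
s_0^{-1}\xi_0+s_1^{-1}\xi_1+s_2^{-1}\xi_2=0,
\]
where $\bar s_v$ is within distance $\kappa$ of the junction on the edge of type $v$, and the $\xi_v$ lie in a fixed finite subset of $D^2\setminus\{0\}$. In some coordinate this relation has two or three nonzero terms. Directly, or by Theorem \ref{known}\,(4), some ratio $s_v/s_{v'}$ with $v\neq v'$ lies in a fixed finite set. But the junctions are at least $n^{1/2}$ apart, so this is impossible for large $n$.

Thus one lift $w$ is bounded at two vertices, and hence on all of $\Delta$. It is associated with an interval $I$ lying in a foreign triangle $\Delta'=\Delta(\eta)$ with top at least $n^{1/3}$. By \eqref{associated}, $\eta$ is bounded on $\Delta$. If $\Delta'$ were bounded, its edges would therefore have length at least $n+n^{1/3}-C\geq n$. The argument above would give a lift of $N_1x$ bounded on $\Delta'$. This lift equals $w$ by \eqref{product}, since both are bounded on $I$. Then $N_1y=\chi(w)$ would be bounded at height $n^{1/3}$ above $I$, contrary to \eqref{sizes}. So $\Delta'$ is unbounded.

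\textbf{Step 3:} If $x$ has a wedge, then it has a half-plane. To see this, apply Proposition \ref{two} to the initial segments of length $n$ of the two edges. By Step 1 and \eqref{associated}, the lift of the first foreign triangle on an edge is bounded at the vertex. That triangle therefore contains the points of the edge at distances between $C$ and $n^{1/2}$ from the vertex. Only finitely many triangles contain a given point, so the same triangle occurs for arbitrarily large $n$. It contains a ray of the edge and has infinite top. Two components of its lift vanish, and it is a half-plane.

\textbf{Step 4:} Suppose that $x$ has a half-plane, with edge of type $v$. Apply Proposition \ref{two} to longer and longer segments of the edge with a fixed centre. Only finitely many triangles come within $C_3$ of the centre. As in Step 3, we obtain a foreign half-plane $\Delta'$ which meets the edge in a ray.

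Now centre the segments at the endpoint of this ray. By Lemma \ref{liouville}, one of the intervals of Proposition \ref{two} lies in $\Delta'$. A second interval must begin within a bounded distance of the endpoint and run in the opposite direction. This gives a third half-plane $\Delta''$.

The three half-planes meet pairwise, so their colours are distinct. Their lifts lie in $K_0,K_1,K_2$, in some order, and are all bounded at the endpoint $z$ of the ray. Hence $x$ is special. Moreover, the element \eqref{rational} belonging to $s(z)x$ is bounded, so it lies in a fixed finite subset of $D$. This element and the colours determine $s(z)x$ up to finitely many choices. Such points $x$ thus form finitely many $\Gamma$-orbits.

\textbf{Step 5:} For every remaining $x\in\X\setminus Z$, all triangles are bounded and have edges shorter than $n_1$. Let $Y$ be the closure of the set of these points. It is $\Gamma$-invariant. For each colour $\chi$ we have $0\notin\chi(Y)$, since a point close to $0$ has a large triangle. By Theorem \ref{known}\,(1), $\chi(Y)$ is a finite set of torsion points. Taking $\chi=(N,0)$ and $\chi=(0,N)$, we see that $Y$ is a finite set of torsion points.
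\end{proof}

\begin{cor}
Let $X\subset\T^2$ be closed with $pX=qX=X$. If $X$ contains a point $(\alpha,\beta)$ with $1,\alpha,\beta$ linearly independent over $\Q$, then $X=\T^2$. Every $S$-invariant probability measure on $\T^2$ which gives positive mass to the set of such points has full support.
\end{cor}

\begin{proof}
None of the sets listed in Theorem \ref{structure} contains such a point. The support of an invariant probability measure is mapped onto itself by $p$ and by $q$.
\end{proof}

The special orbits cannot be omitted from Theorem \ref{structure}. The following is the analogue for $p,q$ of the construction in \cite{LW}.

\begin{example}\label{special}
Let $X$ be the union of the three circles $x_1=0$, $x_2=0$, $x_1+x_2=0$ and the points
\[
(u/p^a,\ u'/q^b),\qquad a,b\geq1,\quad u,u'\in\Z,\quad uq^b+u'p^a=1.
\]
The coordinates of such a point have sum $p^{-a}q^{-b}$, so these points accumulate only on the third circle. Multiplication by $p$ lowers $a$ by one, and multiplication by $q$ lowers $b$ by one; when an exponent reaches $0$, the point lies on a coordinate circle. Hence $X$ is closed and $pX=qX=X$. It has infinitely many isolated points, which come from the special point with lift $((0,-1,0),(0,0,-1))$.
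\end{example}

\begin{rem}
To prove that $S$ is a Glasner set, it would suffice to extend Theorem \ref{three} to open subsets of $\T^j$ for every $j$. Our argument does not do this. In dimension two, two colours determine a point up to finite ambiguity, and this is what makes Lemma \ref{patterns} work. For $j\geq3$, further coordinates remain free along a side, and an estimate such as \eqref{start} need not hold.
\end{rem}

\end{document}
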